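# Spherical functions near a wall and failure of multiplier bounded approximation in higher rank lattices

Claude

*Autonomous unpublished manuscript*

## 1. Multipliers and approximate units

Let $\Gamma$ be a countable discrete group, with left regular representation $\lambda$, reduced C\*-algebra $C_r^*(\Gamma)$ and von Neumann algebra $VN(\Gamma)$. The exponent conjugate to $p$ is written $p'$.

### 1.1. The Fourier algebra and its multipliers

For $1\le p\le\infty$, let $L^p(VN(\Gamma))$ be the noncommutative Lebesgue space of the canonical trace. We write $\lambda(f)$ for the element whose Fourier coefficients are given by the function $f$. Thus $\|\lambda(f)\|_\infty$ is the norm of convolution by $f$ on $\ell^2(\Gamma)$, on either side, and $\|\lambda(f)\|_1$ is the norm of $f$ in the Fourier algebra $A(\Gamma)$. These spaces form a complex interpolation scale [19]. For finitely supported $f$, Hölder's inequality reads
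$$
\Big|\sum_{\gamma}f(\gamma)h(\gamma)\Big|\le\|\lambda(f)\|_p\,\|\lambda(h)\|_{p'} .\tag{1.1.1}
$$

For a function $m$ on $\Gamma$, put
$$
\|m\|_{M_p}=\sup\{\|\lambda(mf)\|_p:\ f\text{ finitely supported},\ \|\lambda(f)\|_p\le1\}.
$$
When $p=\infty$, this is the norm $\|m\|_{MA}$ of $m$ as a pointwise multiplier of $A(\Gamma)$ [5]. Duality and interpolation give
$$
\sup|m|\le\|m\|_{M_p}=\|m\|_{M_{p'}}\le\|m\|_{MA}\le\|m\|_{M_0A},
$$
where the last term is the completely bounded multiplier norm.

### 1.2. Approximate units

By an *approximate unit* we mean a net of finitely supported functions on $\Gamma$ tending to $1$ pointwise. We call it *$p$-bounded* if it is bounded in $M_p$, and *multiplier bounded* if this holds with $p=\infty$. Allowing arbitrary elements of $A(\Gamma)$ in the net changes nothing, because finitely supported functions are dense in $A(\Gamma)$. The group is *weakly amenable* if it has an approximate unit bounded in $M_0A$. Weak amenability and multiplier bounded approximate units are defined similarly for locally compact groups.

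The following facts are known.

**1.2.1.** *(i) A lattice in a second countable locally compact group is weakly amenable if and only if the ambient group is* (Haagerup [7]).

*(ii) A connected simple Lie group with finite center and real rank at most one is weakly amenable* (Cowling and Haagerup [3]). *If the real rank is at least two, it has no multiplier bounded approximate unit* [7].

*(iii) A connected Lie group whose Levi factor has finite center has a multiplier bounded approximate unit only if it is weakly amenable. A semisimple group of this kind is weakly amenable exactly when all its simple factors have real rank at most one* (Cowling, Dorofaeff, Seeger and Wright [2]).

*(iv) The algebra $C^*_r(\mathrm{SL}(3,\mathbb Z))$ fails Grothendieck's approximation property* (de Laat [12]). *In particular $\mathrm{SL}(3,\mathbb Z)$ has no multiplier bounded approximate unit.*

We also need two permanence properties, whose case $p=\infty$ appears in [2, 1.2.2 and 1.2.4].

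**1.2.2.** *If $\Gamma$ has a $p$-bounded approximate unit, then so do its subgroups and its quotients by finite normal subgroups.*

For a subgroup, restrict the functions, noting that its $L^p$ space embeds isometrically in that of $\Gamma$. For a finite normal subgroup $Z$, average the functions over the cosets of $Z$. This does not increase the norm, because the central projection $|Z|^{-1}\sum_{z\in Z}\lambda(z)$ cuts out a copy of $VN(\Gamma/Z)$, with the trace multiplied by a constant.

### The problem and its solution

Statements (ii) and (iii) concern all bounded multipliers, but the passage to lattices in (i) uses complete boundedness. They therefore leave open whether a lattice of higher rank can have a multiplier bounded approximate unit. Equivalently, they do not say whether some sequence of finitely supported multipliers sums every Fourier series in $C_r^*(\Gamma)$. The proof of (iv) takes place in integer Heisenberg subgroups, which a cocompact lattice does not have. We know of no earlier answer for any cocompact lattice in $\mathrm{SL}(3,\mathbb R)$.

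We settle the question for all lattices in semisimple Lie groups with finite center.

**Main Theorem.** *Let $\Gamma$ be a lattice in a connected semisimple Lie group with finite center, and let $r$ be the largest real rank of a simple factor of that group. Then $\Gamma$ has a multiplier bounded approximate unit if and only if $r\le1$, that is, if and only if $\Gamma$ is weakly amenable.*

*Moreover, if $r\ge2$ and*
$$
2+\frac5{2r-3}<p\le\infty,\tag{1.2.3}
$$
*then $\Gamma$ has no $p$-bounded approximate unit.*

**Corollary.** *Suppose that $r\ge2$.*

*(i) For every sequence $(m_j)$ of finitely supported functions on $\Gamma$, there is an element $\lambda(f)$ of $C_r^*(\Gamma)$ such that $\lambda(m_jf)$ does not converge to $\lambda(f)$ in norm.*

*(ii) If $\Gamma$ is cocompact and $\varepsilon>0$, then every finitely supported $m$ equal to $1$ on the ball of radius $R\ge1$ in a fixed word metric satisfies $\|m\|_{MA}\ge c_\varepsilon R^{2r-3-\varepsilon}$.*

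One cannot expect more than polynomial growth in (ii). Cocompact lattices in $\mathrm{SL}(3,\mathbb R)$ have the rapid decay property [14], so the indicator functions of balls have polynomially bounded multiplier norms.

Obstructions to *completely* bounded approximation on $L^p$ were found by Lafforgue and de la Salle [16] and extended in [8], [13] and [21]. For lattices in $\mathrm{SL}_3$, positive results obtained by a fourth moment computation appear in [23]. We do not claim that the range (1.2.3) is sharp. Nor do we decide whether $C^*_r(\Gamma)$ has the approximation property when $\Gamma$ is cocompact, since that property allows finite rank maps other than multipliers.

Our proof keeps the framework of [7] and [2], in which a multiplier is made bi-invariant under a compact group and then tested against a kernel of small convolution norm. Its goal, to show that radial averages converge at infinity at a uniform rate, comes from Lafforgue's work [15], [16]. The additional ingredient is a family of smooth bi-invariant test kernels, concentrated along a wall of the Weyl chamber. Smoothness allows these kernels, and all their translates, to be restricted to the lattice with control of the norm.

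*Plan of the paper.* Section 2 reduces the problem to a differential inequality for bi-invariant functions on a simple Lie group. In Section 3 we state this inequality and deduce it from three propositions. Section 4 collects auxiliary facts about roots and spherical functions, and Section 5 proves the propositions. Section 6 supplies the structure theory and completes the proofs of the results above.

## 2. From the lattice to the Lie group

In Sections 2–5, $G$ is a connected simple Lie group with trivial center and real rank $r\ge2$. We set $S=G\times G'$, where $G'$ is a possibly trivial product of connected noncompact simple Lie groups with trivial center. We let $\Gamma$ be an irreducible lattice in $S$. We fix $p$ satisfying (1.2.3), so that
$$
\sigma:=2r-2-\frac{4r-1}{p}>1 .
$$

### 2.1. Spherical analysis

The material in this subsection is in [9, Chapters I and IV]. We describe it for $G$, and use it for $G'$ and $S$ as well.

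Fix an Iwasawa decomposition $G=K\exp(\mathfrak a)N$, and write $g\in\kappa(g)\exp(H(g))N$. We identify $\mathfrak a$ with its dual by the Killing form. Let $W$ be the Weyl group and $\mathfrak a^+$ the open positive chamber. Let $\Sigma^+$ be the set of positive roots, $\mu_\beta$ the multiplicity of $\beta$, and $\rho=\frac12\sum_{\beta\in\Sigma^+}\mu_\beta\beta$. The set of indivisible positive roots is denoted by $\Sigma_0^+$, and its cardinality by $d+1$.

Let $o$ be the origin of $G/K$, and put $|g|=\operatorname{dist}(o,g\cdot o)$. Then $|\exp H|=|H|$ and $|H(g)|\le|g|$. We call $K$-bi-invariant functions *radial*. Haar measure is normalized so that, for radial $f$,
$$
\int_Gf=\int_{\mathfrak a^+}f(\exp H)J(H)\,dH,\qquad J(H)=\prod_{\beta\in\Sigma^+}(2\sinh\beta(H))^{\mu_\beta}.
$$

For $\nu\in\mathfrak a$, the spherical function
$$
\varphi_\nu(g)=\int_Ke^{\langle i\nu-\rho,H(gk)\rangle}\,dk
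$$
is positive definite. It is an eigenfunction of the Laplacian $\Delta$, with eigenvalue $-|\nu|^2-|\rho|^2$, and it is dominated by $\Xi=\varphi_0$.

By the Gindikin–Karpelevich formula, Harish-Chandra's function $\mathbf c(\nu)$ is a constant multiple of $\prod_{\beta\in\Sigma_0^+}\mathbf c_\beta(\langle\nu,\beta\rangle/|\beta|^2)$, where the $\mathbf c_\beta$ are the rank one $\mathbf c$-functions. Each function $s\,\mathbf c_\beta(s)$ is holomorphic and zero-free near $\mathbb R$, and both it and its reciprocal have polynomial growth on $\mathbb R$. Put
$$
\pi(\nu)=\prod_{\beta\in\Sigma_0^+}\langle\nu,\beta\rangle,\qquad \mathbf b=\pi\mathbf c .
$$
The Plancherel measure $\varpi$ then satisfies
$$
d\varpi(\nu)=c_0|\mathbf c(\nu)|^{-2}d\nu\le C\pi(\nu)^2(1+|\nu|)^C\,d\nu .\tag{2.1.1}
$$

A *symbol* is a $W$-invariant measurable function $a$ on $\mathfrak a$. We set
$$
\Lambda(\nu)=(1+|\rho|^2+|\nu|^2)^{2\dim S},\qquad \|a\|_{q,\Lambda}=\|\Lambda a\|_{L^q(\varpi)} .
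$$
If this norm is finite for some $q\in[1,\infty]$, then $a$ is $\varpi$-integrable, and we define $a^\vee=\int a(\nu)\varphi_\nu\,d\varpi(\nu)$. Every radial $T\in C_c^\infty(G)$ equals $(\widehat T)^\vee$, where $\widehat T(\nu)=\int T\varphi_{-\nu}$.

### 2.2. Restriction to the lattice

For a function $f$ on $S$ and $x,y\in S$, define $f_{x,y}(\gamma)=f(x^{-1}\gamma y)$ for $\gamma\in\Gamma$. Let
$$
I(x)=\#\{\gamma\in\Gamma:\ |x^{-1}\gamma x|\le2\}.
$$
This is a function on $\Gamma\backslash S$. The next lemma is a sampling inequality of Plancherel–Pólya type.

**Lemma 2.2.1.** *If $1\le q\le\infty$ and $a$ is a symbol for $S$ with $\|a\|_{q,\Lambda}<\infty$, then*
$$
\|\lambda(a^\vee_{x,y})\|_q\le C\,\big(I(x)I(y)\big)^{1/(2q')}\,\|a\|_{q,\Lambda}\qquad\forall x,y\in S.
$$

**Proof.** By interpolation, it is enough to treat $q=1$ and $q=\infty$.

The norm of $a^\vee$ in $A(S)$ is at most $\|a\|_{L^1(\varpi)}$. Translations are isometries of $A(S)$, and restriction is a contraction from $A(S)$ to $A(\Gamma)$ [10]. This proves the case $q=1$.

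For $q=\infty$, let $X$ be the symmetric space of $S$, and let $D=(1-\Delta)^{\dim S}$, which has symbol $\Lambda^{1/2}$. Elliptic regularity and homogeneity give
$$
|f(z)|^2\le C\int_{B(z,1)}\big(|f|^2+|Df|^2\big)\qquad\forall z\in X.
$$
No point lies in more than $I(x)$ of the balls $B(\gamma x\cdot o,1)$, $\gamma\in\Gamma$. Hence the operator
$$
E_x:L^2(X)\to\ell^2(\Gamma),\qquad (E_xh)(\gamma)=(D^{-1}h)(\gamma x\cdot o),
$$
has norm at most $CI(x)^{1/2}$.

Let $\mathcal A$ be the invariant operator on $L^2(X)$ with symbol $\Lambda a$, whose norm is $\|a\|_{\infty,\Lambda}$. Since $D^{-1}\mathcal AD^{-1}$ is convolution by $a^\vee$, the $(\gamma',\gamma)$ entry of $E_y\mathcal AE_x^*$ is $a^\vee(x^{-1}\gamma^{-1}\gamma'y)$. So $E_y\mathcal AE_x^*$ is right convolution by $a^\vee_{x,y}$, and the estimate follows. ∎

**Lemma 2.2.2.** *The function $I^{1/2}$ is integrable on $\Gamma\backslash S$.*

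If $\Gamma$ is cocompact, then $I$ is bounded and there is nothing to prove. The general case is postponed to Section 6.

### 2.3. The induced function

We use a smoothed form of the induction procedure in [7, Section 2]. Let $\Omega$ be a Borel fundamental domain for the left action of $\Gamma$ on $S$, chosen bounded if $\Gamma$ is cocompact. Take a radial $\eta\in C_c^\infty(S)$ with $\eta\ge0$ and $\int\eta=1$, and put $\chi=1_\Omega*\eta$.

The function $\chi$ is right invariant under the maximal compact subgroup of $S$, and $\sum_\gamma\chi(\gamma x)=1$. It also satisfies $\|\chi(\cdot\,h)-\chi\|_1\le C|h|$, because $\eta$ does. For $g\in S$, the formula
$$
\omega_g(\gamma)=\frac1{\operatorname{vol}\Omega}\int_S\chi(x)\,\chi(\gamma^{-1}xg)\,dx
$$
defines a probability measure on $\Gamma$. This measure depends radially on $g$, and unfolding gives $\|\omega_{gh}-\omega_g\|_{\ell^1}\le C|h|$. For fixed $\gamma$, the function $g\mapsto\omega_g(\gamma)$ vanishes at infinity, since $\chi\in L^2(S)$.

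Fix a real radial $\eta'\in C_c^\infty(G')$ with $\int(\eta')^2=1$. To a finitely supported function $m$ on $\Gamma$ we associate
$$
\Phi(g)=\int_{G'}\sum_\gamma m(\gamma)\,\omega_{(g,g')}(\gamma)\,\eta'(g')^2\,dg'\qquad(g\in G).
$$
This function is radial and vanishes at infinity.

**Lemma 2.3.1.** *There is a constant $c>0$ such that, whenever $\|m\|_{M_p}\le c$,*
$$
|\Phi(g)|\le1,\qquad|\Phi(gh)-\Phi(g)|\le|h|\qquad\forall g,h\in G,\tag{2.3.1}
$$
*and*
$$
\Big|\int_G\Phi(gz)\,T(g)\,a^\vee(g)\,dg\Big|\le\|\widehat T\|_{p,\Lambda}\,\|a\|_{p',\Lambda}\tag{2.3.2}
$$
*for all $z\in G$, all radial $T\in C^\infty_c(G)$, and all symbols $a$ with $\|a\|_{p',\Lambda}<\infty$.*

**Proof.** The bounds (2.3.1) follow from the properties of $\omega_g$ and the inequality $\sup|m|\le\|m\|_{M_p}$.

Put $U=T\otimes\eta'$ and $V=a^\vee\otimes\eta'$. The weighted norms of their symbols on $S$ are at most $C\|\widehat T\|_{p,\Lambda}$ and $C\|a\|_{p',\Lambda}$ respectively. Write the integral in (2.3.2) as an integral over $g\in S$, insert the definition of $\omega_{gz}$, and substitute $y=\gamma^{-1}xg$. The result is
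$$
\frac1{\operatorname{vol}\Omega}\iint_{S\times S}\chi(x)\,\chi(yz)\sum_\gamma m(\gamma)\,U_{x,y}(\gamma)\,V_{x,y}(\gamma)\,dx\,dy .
$$
By (1.1.1) and Lemma 2.2.1, the modulus of the inner sum is at most
$$
C\|m\|_{M_p}\,I(x)^{1/2}I(y)^{1/2}\,\|\widehat T\|_{p,\Lambda}\|a\|_{p',\Lambda}.
$$
Finally, $\int_S\chi(yz)I(y)^{1/2}dy=\int_{\Gamma\backslash S}I^{1/2}$ for every $z$, and this is finite by Lemma 2.2.2. ∎

### 2.4. Failure of approximation

Fix $\zeta\in C_c^\infty(\mathfrak a^+)$ with $\zeta\ge0$ and $\int\zeta=1$. For a radial function $\Phi$ and $R\ge1$, set
$$
\Phi_R=\int_{\mathfrak a}\Phi(\exp RY)\,\zeta(Y)\,dY .
$$

**Proposition 2.4.1.** *Suppose that, for each $\varepsilon>0$, all radial functions $\Phi$ satisfying (2.3.1) and (2.3.2) obey*
$$
\Big|\frac{d}{dR}\Phi_R\Big|\le C_\varepsilon R^{-\sigma+\varepsilon}\qquad\forall R\ge1.\tag{2.4.1}
$$
*Then there are probability measures $\bar\omega_R$ on $\Gamma$ such that*
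$$
\Big|\sum_\gamma m(\gamma)\bar\omega_R(\gamma)\Big|\le C'_\varepsilon R^{1-\sigma+\varepsilon}\|m\|_{M_p}\tag{2.4.2}
$$
*for all finitely supported $m$. Consequently $\Gamma$ has no $p$-bounded approximate unit.*

**Proof.** Take
$$
\bar\omega_R=\iint\omega_{(\exp RY,g')}\,\zeta(Y)\,\eta'(g')^2\,dY\,dg'.
$$
The sum in (2.4.2) is then $\Phi_R$, where $\Phi$ is the function induced by $m$, and it tends to $0$ as $R\to\infty$. We may assume that $\|m\|_{M_p}=c$ and $\varepsilon<\sigma-1$. Integrating (2.4.1) from $R$ to $\infty$ gives (2.4.2).

A $p$-bounded approximate unit is uniformly bounded, so along it the left side of (2.4.2) tends to $1$ for each fixed $R$. This contradicts (2.4.2) when $R$ is large. ∎

## 3. The main estimate and outline of its proof

**Notation.** In Sections 3–5, constants may depend on $S$, on $p$, and on fixed auxiliary functions and integers. They never depend on $\Phi$, on the functions $F$ and $u$ below, or on the large parameters $R$ and $\ell$. We write $\lesssim$ for inequality up to such a constant.

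**Theorem 3.1.** *Every radial function $\Phi$ on $G$ that satisfies (2.3.1) and (2.3.2) also satisfies (2.4.1).*

For a function $F$ on $\mathfrak a$, define the radial function
$$
\mathcal PF(g)=\int_KF(H(gk))\,dk .
$$
For a simple root $\alpha$, put $H_\alpha=\alpha/|\alpha|^2$. Let $n_\alpha$ be the number of roots in $\Sigma_0^+\setminus\{\alpha\}$ that are not orthogonal to $\alpha$. We shall see in Lemma 4.1 that $n_\alpha\ge2r-2$.

*Remark.* The following picture is not needed for the proof. Recentering $\Phi$ at a distant point and averaging over $K$ produces, approximately, a function $\mathcal PF$, where $F$ is a translate of $\Phi\circ\exp$. On a large scale, $\mathcal PF$ has a crease along the wall $\alpha=0$, of slope $\partial_{H_\alpha}F$. A crease of length $\ell$ costs about $\ell^{n_\alpha}$ times its slope in the multiplier norm, so the slope must be very small. A related loss caused by Weyl symmetry occurs for Fourier series on compact Lie groups [22].

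The first proposition describes distant translates.

**Proposition 3.2.** *If $\Phi$ is radial and satisfies (2.3.1), then*
$$
\big|\Phi(g\exp Y)-\Phi(\exp(H(g)+Y))\big|\lesssim\exp\Big(C|g|-\min_{\beta\in\Sigma^+}\beta(Y)\Big)\qquad\forall g\in G,\ Y\in\mathfrak a^+.
$$

The second localizes $\Xi$.

**Proposition 3.3.** *Let $A\ge1$. For each $\ell\ge1$ there is a symbol $a_\ell$ such that $a_\ell^\vee(g)=\Xi(g)$ whenever $|g|\le A\ell$, and*
$$
\|a_\ell\|_{p',\Lambda}\lesssim\ell^{(r+2d+2)/p}.
$$

The third provides the test kernels.

**Proposition 3.4.** *Let $\alpha$ be a simple root, and write $n=n_\alpha$. There are constants $A\ge1$ and $C_\alpha\neq0$, and, for large $\ell$, radial functions $T_\ell\in C^\infty_c(G)$ supported in $\{|g|\le A\ell\}$, with the following properties.*

*(i) $\displaystyle\int|T_\ell|\,\Xi\lesssim\ell^{n}$ and $\|\widehat T_\ell\|_{p,\Lambda}\lesssim\ell^{-(r-1+2d-2n)/p}$.*

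*(ii) For every bounded $F\in C^2(\mathfrak a)$,*
$$
\Big|\ell^{-n}\!\int_G(\mathcal PF)\,T_\ell\,\Xi-C_\alpha\,\partial_{H_\alpha}F(0)\Big|
\lesssim\epsilon_\ell|\nabla F(0)|+\ell\sup_{|H|\le A\ell}|\nabla^2F(H)|+e^{-c\ell}\|F\|_\infty ,
$$
*where $c>0$, and $\epsilon_\ell$ is independent of $F$ and tends to $0$ as $\ell\to\infty$.*

We first show how these statements imply the theorem.

**Proof of Theorem 3.1.** Choose one constant $A$ that serves for all simple roots. Fix $\delta\in(0,1)$, let $R$ be large, and put $\ell=R^{1-\delta}$. For $u\in C_c^\infty(\mathfrak a)$, define
$$
F_u(H)=\int_{\mathfrak a}\Phi(\exp(H+Y))\,u(Y)\,dY .
$$
This is a smooth function, bounded by $\|u\|_1$.

Suppose that $\beta\ge c_1R$ on the support of $u$ for all $\beta\in\Sigma^+$, where $c_1>0$ is fixed. By Proposition 3.2, for $|g|\le A\ell$,
$$
\mathcal PF_u(g)=\int_K\int_{\mathfrak a}\Phi(gk\exp Y)\,u(Y)\,dY\,dk+O\big(e^{-c_1R/2}\|u\|_1\big).
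$$
Integrate this against $T_\ell\,\Xi=T_\ell\,a_\ell^\vee$, and apply (2.3.2) with $z=k\exp Y$. Propositions 3.3 and 3.4(i) give
$$
\ell^{-n_\alpha}\Big|\int_G(\mathcal PF_u)\,T_\ell\,\Xi\Big|\lesssim\ell^{(2n_\alpha+3)/p-n_\alpha}\|u\|_1\le\ell^{-\sigma}\|u\|_1 .
$$
The last step uses $n_\alpha\ge2r-2$ and $p>2$.

Now apply Proposition 3.4(ii) for every simple root. The vectors $H_\alpha$ form a basis of $\mathfrak a$, so the terms $\epsilon_\ell|\nabla F_u(0)|$ can be absorbed when $R$ is large. We obtain
$$
|\nabla F_u(0)|\lesssim\ell^{-\sigma}\|u\|_1+\ell\sup_{|H|\le A\ell}|\nabla^2F_u(H)| .\tag{3.1}
$$

Next we iterate this inequality. Fix $f\in C_c^\infty(\mathfrak a^+)$, put $f_R=R^{-r}f(\cdot/R)$, and set
$$
D_j=\sup_{|H|\le(j-1)A\ell}|\nabla^jF_{f_R}(H)| .
$$
Differentiating $f_R$ shows that $D_j\lesssim R^{-j}$.

Consider a derivative of $F_{f_R}$ of order $j-1$, translated by a vector of length at most $(j-1)A\ell$. It has the form $F_u$ with $\|u\|_1\lesssim R^{1-j}$. For fixed $j$ and large $R$, this $u$ satisfies the support condition. So (3.1) yields
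$$
D_j\lesssim\ell^{-\sigma}R^{1-j}+\ell D_{j+1}.
$$
After $j$ steps we have $D_1\lesssim\ell^{-\sigma}+\ell^jR^{-j-1}$. Choosing $j\ge\sigma/\delta$, we conclude that
$$
|\nabla F_{f_R}(0)|\lesssim R^{-\sigma(1-\delta)}.\tag{3.2}
$$
For $R$ in a bounded range, (3.2) is trivial.

Finally, take orthonormal coordinates $Y_1,\dots,Y_r$ on $\mathfrak a$, and let $f^{(j)}(Y)=Y_j\zeta(Y)$. Then $\partial_R\zeta_R=-\sum_j\partial_j\big(f^{(j)}_R\big)$, whence
$$
\frac d{dR}\Phi_R=\sum_{j=1}^r\partial_jF_{f^{(j)}_R}(0).
$$
Since $\delta$ is arbitrary, (3.2) implies (2.4.1). ∎

## 4. Auxiliary lemmas

Fix a simple root $\alpha$, and write $n=n_\alpha$ and $\mathfrak b=\alpha^\perp$. We decompose vectors as
$$
H=tH_\alpha+B,\qquad\nu=s\alpha+\nu'\qquad(s,t\in\mathbb R,\ \ B,\nu'\in\mathfrak b).
$$
Lebesgue measure on $\mathfrak b$ is normalized so that $dH=dt\,dB$. Let $\mathfrak b^+$ be the open cone in $\mathfrak b$ on which all simple roots other than $\alpha$ are positive. Put
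$$
\pi^\alpha(\nu)=\prod_{\beta\in\Sigma_0^+\setminus\{\alpha\}}\langle\nu,\beta\rangle,\qquad
\pi_0(\nu')=\prod_{\beta\in\Sigma_0^+,\ \beta\perp\alpha}\langle\nu',\beta\rangle .
$$
These polynomials have degrees $d$ and $d-n$.

**Lemma 4.1.** *(i) The integer $n$ is even, and $n\ge2r-2$.*

*(ii) We have $\pi^\alpha(s\alpha+\nu')=\sum_{j=0}^{n/2}s^{2j}P_j(\nu')$, where $P_j$ is homogeneous of degree $d-2j$, and $P_{n/2}$ is a nonzero multiple of $\pi_0$.*

*(iii) The polynomial $\pi_0(\partial)(\pi^\alpha|_{\mathfrak b})$ is not zero.*

**Proof.** The reflection in $\alpha$ permutes $\Sigma_0^+\setminus\{\alpha\}$. It groups the $n$ roots not orthogonal to $\alpha$ into pairs, and the two roots in a pair have the same restriction to $\mathfrak b$. This proves (ii) and shows that $n$ is even.

The span of the roots not orthogonal to $\alpha$ is preserved by the reflections in those roots. It is also preserved by the reflections in roots orthogonal to $\alpha$, since these permute the spanning set. As $W$ acts irreducibly, the span is $\mathfrak a$. The restrictions of the $n/2$ pairs therefore span the dual of $\mathfrak b$, so $n/2\ge r-1$.

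For (iii), write $\pi^\alpha|_{\mathfrak b}=\pi_0q$, where $q$ is a nonzero real homogeneous polynomial. Then $q(\partial)\pi_0(\partial)(\pi_0q)>0$, because $P(\partial)P>0$ for every nonzero real homogeneous polynomial $P$. ∎

Let $M$ be the centralizer of $\mathfrak b$ in $G$, and let $K_\alpha=K\cap M$. The group $M$ is reductive, of semisimple real rank one. Its Langlands decomposition shows that $H(\exp(tH_\alpha)k)\in\mathbb RH_\alpha$ for $k\in K_\alpha$. Write this vector as $\tau(t,k)H_\alpha$, so that $|\tau(t,k)|\le|t|$. With $\rho_\alpha=\frac12\mu_\alpha+\mu_{2\alpha}$, define
$$
\psi_s(t)=\int_{K_\alpha}e^{(is-\rho_\alpha)\tau(t,k)}dk,\qquad
e_l=\partial_s^{2l}\psi_s\big|_{s=0},\qquad
h(t)=\int_{K_\alpha}\tau(t,k)\,dk .
$$
The $\psi_s$ are the rank one spherical functions. They are entire and even in $s$, and smooth and even in $t$. Since $h$ is the value of $-i\partial_s\psi_s$ at $s=-i\rho_\alpha$, it is also smooth and even.

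Set
$$
J_\alpha(t)=(2\sinh t)^{\mu_\alpha}(2\sinh2t)^{\mu_{2\alpha}},\qquad
\mathcal L=-\partial_t^2-\frac{J_\alpha'}{J_\alpha}\partial_t-\rho_\alpha^2 .
$$
The operator $\mathcal L$ acts on smooth even functions, it is formally symmetric for the measure $J_\alpha\,dt$ on $(0,\infty)$, and $\mathcal L\psi_s=s^2\psi_s$. Differentiation in $s$ gives
$$
\mathcal L^je_l=0\qquad\text{whenever }j>l.\tag{4.1}
$$

**Lemma 4.2.** *For every $j\ge0$, the function $\mathcal L^j(\psi_0h)$ is not identically zero.*

**Proof.** For small complex $s\ne0$ and $t\ge1$, the Harish-Chandra expansion in rank one [9, Chapter IV, §5] reads
$$
e^{\rho_\alpha t}\psi_s(t)=\mathbf c_\alpha(s)e^{ist}\Psi_s(t)+\mathbf c_\alpha(-s)e^{-ist}\Psi_{-s}(t).
$$
Here $\Psi_s(t)$ is holomorphic in $s$ near $0$, and $\Psi_s(t)=1+O(e^{-2t})$ uniformly there. Multiply by $s$ and differentiate $2l+1$ times at $s=0$. Since $\mathbf c_\alpha$ has a simple pole at $0$, we find that
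$$
e_l(t)\sim C_l\,t^{2l+1}e^{-\rho_\alpha t}\quad\text{as }t\to\infty,\qquad C_l\neq0 .
$$

The kernel of $\mathcal L$ on smooth even functions is one dimensional, because $J_\alpha$ times the Wronskian of two solutions is constant and vanishes at $0$. So the kernel of $\mathcal L^j$ has dimension at most $j$, and by (4.1) it is spanned by $e_0,\dots,e_{j-1}$. Every nonzero element of this kernel is thus asymptotic to a nonzero multiple of $e^{-\rho_\alpha t}$ times an *odd* power of $t$.

By the Bruhat decomposition of $M$, almost every $k\in K_\alpha$ can be written $\bar y\,x$. Here $\bar y$ belongs to the unipotent group of the roots $-\alpha$ and $-2\alpha$, and $x$ belongs to the minimal parabolic subgroup. Then
$$
H(e^{tH_\alpha}k)=H(e^{tH_\alpha}\bar y\,e^{-tH_\alpha})+tH_\alpha+H(x),
$$
so $\tau(t,k)/t\to1$ as $t\to\infty$. By dominated convergence, $h(t)\sim t$. Hence $\psi_0h\sim C_0t^2e^{-\rho_\alpha t}$, and this power of $t$ is even. ∎

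We next recall the asymptotics of spherical functions along a wall. Put $\mathbf c^\alpha(\nu)=\mathbf c(\nu)/\mathbf c_\alpha(s)$ and $\mathbf b^\alpha=\pi^\alpha\mathbf c^\alpha$. The function $\mathbf b^\alpha$ is smooth and of polynomial growth, and $\mathbf b^\alpha(0)\ne0$. For regular $\nu\in\mathfrak a$, let
$$
\varphi^M_\nu(H)=\psi_s(t)e^{i\langle\nu',B\rangle},\qquad
\theta_\nu(H)=\frac12\sum_{w\in W}\mathbf c^\alpha(w\nu)\,\varphi^M_{w\nu}(H).
$$

The following theorem goes back to Harish-Chandra. In this uniform form it is [6, Theorems 5.9.3(b) and 5.9.4]; see also [11, Theorem 3.2].

*For each $\epsilon>0$ there are $C,c>0$ such that*
$$
\big|e^{\rho(H)}\varphi_\nu(\exp H)-e^{\rho_\alpha t}\theta_\nu(H)\big|\le C(1+|\nu|)^Ce^{-c|H|}\tag{4.2}
$$
*for all regular $\nu\in\mathfrak a$ and all $H\in\overline{\mathfrak a^+}$ such that $\beta(H)>\epsilon|H|$ for every simple root $\beta\neq\alpha$.*

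Note that $\rho(H)=\rho_\alpha t+\rho(B)$.

**Lemma 4.3.** *The function $\nu\mapsto\theta_\nu(H)$ extends smoothly to $\mathfrak a$, so (4.2) holds for all $\nu\in\mathfrak a$. Further,*
$$
\theta_0(tH_\alpha+B)=\sum_{0\le l\le d/2}e_l(t)\,Q_l(B),
$$
*where $Q_l$ is a polynomial of degree at most $d-2l$, and the part of $Q_0$ of degree $d$ is a nonzero multiple of $\pi^\alpha|_{\mathfrak b}$.*

**Proof.** Put $f(\nu)=\langle\nu,\alpha\rangle\,\mathbf b^\alpha(\nu)\varphi_\nu^M(H)$. Since $\pi(w\nu)=\det(w)\pi(\nu)$,
$$
\pi(\nu)\theta_\nu(H)=\frac12\sum_{w\in W}\det(w)f(w\nu).
$$
The right side is smooth and skew under $W$, so it is $\pi$ times a smooth function. This proves the first assertion.

Apply $\pi(\partial_\nu)$ to both sides at $\nu=0$. Writing $\partial_\alpha\pi$ for the derivative of $\pi$ in the direction $\alpha$, we get
$$
(\pi(\partial)\pi)\,\theta_0(H)=\frac{|W|}2\,(\partial_\alpha\pi)(\partial_\nu)\Big[\mathbf b^\alpha(\nu)\,\psi_s(t)\,e^{i\langle\nu',B\rangle}\Big]_{\nu=0}.
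$$
The operator on the right is homogeneous of order $d$, and $\psi_s$ is even in $s$. Leibniz's rule therefore gives the stated expansion. The terms of degree $d$ in $B$ arise when all derivatives fall on the exponential. They add up to a nonzero constant times $\psi_0(t)\,\partial_\alpha\pi(B)$, and $\partial_\alpha\pi=|\alpha|^2\pi^\alpha$ on $\mathfrak b$. ∎

**Lemma 4.4.** *Let $t_0>0$, and let $E\subset\mathfrak b^+$ be compact. As $\ell\to\infty$,*
$$
\int_KH\big(e^{tH_\alpha}\kappa(e^Bk)\big)\,dk\longrightarrow h(t)H_\alpha,
$$
*uniformly for $0\le t\le t_0$ and $B\in\ell E$.*

**Proof.** If $k_1\in K_\alpha$, then $\kappa(e^Bk_1k)=k_1\kappa(e^Bk)$. The integral therefore equals $\int_KZ(t,\kappa(e^Bk))\,dk$, where
$$
Z(t,k')=\int_{K_\alpha}H(e^{tH_\alpha}k_1k')\,dk_1 .
$$
The function $Z$ is continuous on $[0,t_0]\times K$, and it equals $h(t)H_\alpha$ when $k'\in K_\alpha$.

Almost every $k\in K$ lies in a coset $\bar yMN$, with $\bar y$ in the unipotent radical of the parabolic subgroup opposite to $MN$. For such $k$,
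$$
e^BkMN=(e^B\bar ye^{-B})MN\longrightarrow MN
$$
in $G/MN=K/K_\alpha$, uniformly for $B\in\ell E$. Thus the distance from $\kappa(e^Bk)$ to $K_\alpha$ tends to $0$, and dominated convergence finishes the proof. ∎

## 5. Proofs of Propositions 3.2–3.4

### 5.1. Proof of Proposition 3.2

Write $g=\kappa(g)e^{H(g)}y$ with $y\in N$. Then
$$
ge^Y=\kappa(g)\,e^{H(g)+Y}\,(e^{-Y}ye^Y).
$$
By (2.3.1), the difference to be estimated is at most
$$
|e^{-Y}ye^Y|\lesssim\|\operatorname{Ad}(e^{-Y})\log y\|\lesssim e^{-\min_\beta\beta(Y)}\|\log y\| .
$$
We have $|y|\le|H(g)|+|g|\le2|g|$, so $\|\operatorname{Ad}y\|\le e^{C|g|}$. As $\operatorname{Ad}y$ is unipotent, $\operatorname{ad}(\log y)$ is a fixed polynomial in $\operatorname{Ad}y$. Hence $\|\log y\|\lesssim e^{C'|g|}$. ∎

### 5.2. Proof of Proposition 3.3

Choose a $W$-invariant $f\in C_c^\infty(\mathfrak a)$ that agrees with $\pi^2/(\pi(\partial)^2\pi^2)$ near the ball of radius $A$. Then $q=\pi(\partial)^2f$ equals $1$ on that ball. Moreover,
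$$
q(H)=\int_{\mathfrak a}\pi(\nu)^2f_1(\nu)\,e^{i\langle\nu,H\rangle}d\nu
$$
for some $W$-invariant Schwartz function $f_1$. Put $d_1=r+2d+2$. Then
$$
\int_Kq\big(H(gk)/\ell\big)\,e^{-\rho(H(gk))}dk=\ell^{d_1}\int_{\mathfrak a}f_1(\ell\nu)\,\varphi_\nu(g)\,\pi(\nu)^2d\nu .
$$
The left side is $\Xi(g)$ if $|g|\le A\ell$, because $|H(gk)|\le|g|$. The right side is $a_\ell^\vee(g)$, where
$$
a_\ell(\nu)=c_0^{-1}\ell^{d_1}f_1(\ell\nu)\,|\mathbf b(\nu)|^2 .
$$
By (2.1.1) and scaling, $\|a_\ell\|_{p',\Lambda}\lesssim\ell^{d_1-d_1/p'}=\ell^{d_1/p}$. ∎

### 5.3. Proof of Proposition 3.4

*Construction of the kernels.* By Lemma 4.2, there is an even $v_0\in C_c^\infty(\mathbb R)$ such that $v=\mathcal L^dv_0$ satisfies
$$
\int_0^\infty(\mathcal L^{n/2}v)\,\psi_0h\,J_\alpha\,dt\ne0 .\tag{5.3.1}
$$
By (4.1),
$$
\int_0^\infty(\mathcal L^jv)\,e_l\,J_\alpha\,dt=0\qquad(j\ge0,\ \ l\le d/2).\tag{5.3.2}
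$$
By Lemma 4.1 and integration by parts, there is $\xi\in C^\infty_c(\mathfrak b^+)$ such that
$$
\int_{\mathfrak b}\pi^\alpha\,P_{n/2}(i\partial)\xi\;dB\neq0.\tag{5.3.3}
$$

Let $\operatorname{supp}v\subset[-t_0,t_0]$, and put $\xi_\ell=\ell^{1-r}\xi(\cdot/\ell)$. Define
$$
u_\ell(t,B)=\sum_{j=0}^{n/2}(\mathcal L^jv)(t)\,\big(P_j(i\partial)\xi_\ell\big)(B).
$$
Below, double integrals are over $t>0$ and $B\in\mathfrak b$. Since $P_j$ has degree $d-2j\ge d-n$,
$$
\iint|u_\ell|\,J_\alpha\,dt\,dB\lesssim\ell^{n-d}.\tag{5.3.4}
$$

For large $\ell$, every positive root not proportional to $\alpha$ is at least $c\ell$ on the support of $u_\ell$. Let $T_\ell$ be the radial function given on the closed chamber by
$$
T_\ell\big(\exp(tH_\alpha+B)\big)=e^{-\rho(B)}u_\ell(t,B).
$$
Its support meets no wall except possibly $t=0$, and $u_\ell$ is even in $t$. So $T_\ell\circ\exp$ is a smooth $W$-invariant function on $\mathfrak a$, and hence $T_\ell$ is smooth on $G$ [4]. Choose $A\ge1$ so that $t_0|H_\alpha|+|B|\le A\ell$ for all $B\in\operatorname{supp}\xi_\ell$.

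On the support of $T_\ell$ in the closed chamber,
$$
J(H)=J_\alpha(t)\,e^{2\rho(B)}\big(1+O(e^{-c\ell})\big).
$$
On the same set, Lemma 4.3 and (4.2) give $|\theta_0|\lesssim\ell^d$ and $e^{\rho(B)}\Xi(\exp H)\lesssim\ell^d$. Together with (5.3.4), these bounds show that $\int|T_\ell|\,\Xi\lesssim\ell^n$.

Using (4.2) again, and $|\varphi_\nu|\le\Xi$, we find that for every bounded radial function $f$,
$$
\int_Gf\,T_\ell\,\varphi_\nu=\iint f(\exp H)\,u_\ell\,\theta_\nu\,J_\alpha\,dt\,dB+O\big((1+|\nu|)^Ce^{-c\ell}\|f\|_\infty\big).\tag{5.3.5}
$$

*The norm of the spherical transform.* Put
$$
\tilde v(s)=\int_0^\infty v\,\psi_s\,J_\alpha\,dt,\qquad
\tilde\xi(\nu')=\int_{\mathfrak b}\xi(B)e^{i\langle\nu',B\rangle}dB .
$$
Both functions decrease rapidly. For $\tilde v$, this holds because $|\psi_s|\le1$ and $s^{2j}\tilde v$ is the transform of $\mathcal L^jv$. Lemma 4.1(ii) gives
$$
\iint u_\ell\,\varphi_\nu^M\,J_\alpha\,dt\,dB=\pi^\alpha(\nu)\,\tilde v(s)\,\tilde\xi(\ell\nu').
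$$
The factor $\pi^\alpha$ cancels all the poles of $\mathbf c^\alpha$ on $\mathfrak a$. Taking $f=1$ in (5.3.5), we obtain
$$
\widehat T_\ell(-\nu)=\frac12\sum_{w\in W}\Theta_\ell(w\nu)+\mathcal E_\ell(\nu),\qquad
\Theta_\ell(\nu)=\mathbf b^\alpha(\nu)\,\tilde v(s)\,\tilde\xi(\ell\nu'),
$$
where $|\mathcal E_\ell(\nu)|\lesssim(1+|\nu|)^Ce^{-c\ell}$.

For every $j$,
$$
|\Theta_\ell(\nu)|\lesssim(1+|s|)^{-j}(1+\ell|\nu'|)^{-j}.
$$
By (2.1.1), $d\varpi\lesssim\pi_0(\nu')^2(1+|\nu|)^Cd\nu$. The space $\mathfrak b$ has dimension $r-1$ and $\pi_0$ has degree $d-n$, so scaling in $\nu'$ gives
$$
\|\Lambda\Theta_\ell\|_{L^p(\varpi)}\lesssim\ell^{-(r-1+2d-2n)/p}.
$$

To handle $\mathcal E_\ell$ we need a second bound, useful for large $\nu$. The radial part of $\Delta$ is
$$
\Delta_{\mathfrak a}+\sum_{\beta\in\Sigma^+}\mu_\beta\coth\beta(H)\,\partial_\beta .
$$
The terms belonging to $\alpha$ and $2\alpha$ act continuously on smooth even functions of $t$. The coefficients of the other terms, and all their derivatives, are bounded on the support of $T_\ell$, uniformly in $\ell$. Hence $|\Delta^jT_\ell|\lesssim e^{-\rho(B)}$ there, and $\int|\Delta^jT_\ell|\,\Xi\lesssim\ell^{d+r-1}$.

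It follows that $\widehat T_\ell$, and therefore $\mathcal E_\ell$, is $O(\ell^{d+r-1}(1+|\nu|)^{-2j})$ for every $j$. The geometric mean of the two bounds on $\mathcal E_\ell$ shows that $\|\Lambda\mathcal E_\ell\|_{L^p(\varpi)}\lesssim e^{-c\ell/3}$. Since $\Lambda$ and $\varpi$ are invariant under $W$ and under $\nu\mapsto-\nu$, this proves (i).

*The pairing with $\mathcal PF$.* Write $\mathcal R=\ell\sup_{|H|\le A\ell}|\nabla^2F(H)|$. Let $0\le t\le t_0$ and $B\in\operatorname{supp}\xi_\ell$. The Iwasawa projection satisfies
$$
H(e^{tH_\alpha}e^Bk)=H(e^Bk)+H\big(e^{tH_\alpha}\kappa(e^Bk)\big).
$$
The first summand has length at most $|B|$, and the second has length at most $t_0|H_\alpha|$. On the segment from the first summand to the sum, $\nabla F=\nabla F(0)+O(\mathcal R)$. Integrating over $k$ and using Lemma 4.4, we get
$$
\mathcal PF\big(e^{tH_\alpha+B}\big)=\mathcal PF(e^B)+h(t)\,\partial_{H_\alpha}F(0)+O\big(\epsilon_\ell|\nabla F(0)|+\mathcal R\big),\tag{5.3.6}
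$$
where $\epsilon_\ell\to0$.

Insert (5.3.6) into (5.3.5), with $f=\mathcal PF$ and $\nu=0$. The term $\mathcal PF(e^B)$ does not depend on $t$, so by Lemma 4.3 and (5.3.2) it contributes exactly zero. By (5.3.4), the error term contributes $O\big(\ell^n(\epsilon_\ell|\nabla F(0)|+\mathcal R)\big)$.

The coefficient of $\partial_{H_\alpha}F(0)$ is
$$
\sum_{j=0}^{n/2}\ \sum_{0\le l\le d/2}\Big(\int_0^\infty(\mathcal L^jv)\,e_l\,h\,J_\alpha\,dt\Big)\Big(\int_{\mathfrak b}Q_l\,P_j(i\partial)\xi_\ell\;dB\Big).
$$
By scaling, the second factor is $O(\ell^{2j-2l})$. Only the term with $j=n/2$ and $l=0$ can have size $\ell^n$. By (5.3.1), (5.3.3) and the description of $Q_0$ in Lemma 4.3, the sum equals $C_\alpha\ell^n+O(\ell^{n-1})$ with $C_\alpha\neq0$. Replacing $\epsilon_\ell$ by $\epsilon_\ell+\ell^{-1}$ gives (ii). ∎

## 6. Failure of approximation for lattices in semisimple groups

It remains to control the cusps and to remove the assumptions made at the start of Section 2.

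**Proof of Lemma 2.2.2.** Put $U_j=\{g\in S:|g|\le j\}$. Suppose that $y\in xU_1$ and $|y^{-1}\gamma y|\le2$. Then $\gamma y\in xU_3$. So $I(y)\le\sum_\gamma1_{xU_3}(\gamma y)$ on $\Gamma xU_1$, and unfolding gives
$$
\int_{\Gamma\backslash\Gamma xU_1}I\le\operatorname{vol}(U_3)\qquad\forall x\in S.\tag{6.1}
$$

We claim that for each $j\ge1$ there is a measurable set $X_j\subset\Gamma\backslash S$ which is covered by at most $Cj^C$ sets $\Gamma\backslash\Gamma xU_1$, and whose complement has measure at most $Ce^{-cj}$.

This property is preserved on passing to a commensurable lattice, and on dividing the ambient group by a compact normal subgroup. Since $\Gamma$ is irreducible and $S$ has real rank at least two, Margulis's arithmeticity theorem [17, Chapter IX] reduces the claim to the group of integer points of a semisimple $\mathbb Q$-group.

For that group we use reduction theory [1, §§12–15]. The quotient is covered by finitely many left translates of a Siegel set $E\exp(\mathcal C)K_1$. Here $E$ and $K_1$ are compact, and $\mathcal C$ is a translate of the closed positive chamber of a maximal $\mathbb Q$-split torus. The set
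$$
\bigcup_{Y\in\mathcal C}e^{-Y}Ee^Y
$$
is relatively compact. In the variable $Y$, Haar measure has density proportional to $e^{-2\rho_{\mathbb Q}(Y)}$, where $\rho_{\mathbb Q}$ is the half sum of the positive $\mathbb Q$-roots with multiplicities. This density is $O(e^{-c|Y|})$ on $\mathcal C$.

The part of the Siegel set where $|Y|\le j$ is therefore covered by polynomially many left translates of $U_1$, and the rest has exponentially small measure. This proves the claim.

Put $X_0=\emptyset$. The sets $X_j\setminus X_{j-1}$ cover almost all of $\Gamma\backslash S$. By (6.1) and the Cauchy–Schwarz inequality,
$$
\int_{\Gamma\backslash S}I^{1/2}\le\sum_{j\ge1}\Big(\operatorname{vol}(X_j\setminus X_{j-1})\int_{X_j}I\Big)^{1/2}\le C\sum_{j\ge1}j^{C/2}e^{-cj/2}<\infty .\qquad∎
$$

**Proof of the Main Theorem.** If $r\le1$, then $\Gamma$ is weakly amenable by 1.2.1, and so it has a multiplier bounded approximate unit.

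Suppose that $r\ge2$, that $p$ satisfies (1.2.3), and that $\Gamma$ has a $p$-bounded approximate unit. Divide the ambient group by the compact normal subgroup generated by its center and its compact factors. The quotient is a direct product of noncompact simple groups with trivial center. The image $\Gamma_0$ of $\Gamma$ is a lattice in it, and the kernel of $\Gamma\to\Gamma_0$ is finite.

By [20, Theorem 5.22] or [18, §4.3], a subgroup of finite index in $\Gamma_0$ is a product of irreducible lattices in complementary subproducts. One of these subproducts has the form $S=G\times G'$, with $G$ simple of real rank $r$. Let $\Gamma_1$ be the corresponding irreducible lattice.

By 1.2.2, $\Gamma_1$ has a $p$-bounded approximate unit. This contradicts Proposition 2.4.1, whose hypothesis is Theorem 3.1. The case $p=\infty$ gives the assertion about multiplier bounded approximate units. ∎

**Proof of the Corollary.** Suppose that $\lambda(m_jf)\to\lambda(f)$ for every $\lambda(f)\in C^*_r(\Gamma)$. Then $m_j\to1$ pointwise, and $\sup_j\|m_j\|_{MA}<\infty$ by the uniform boundedness principle. The Main Theorem excludes this, which proves (i).

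For (ii), average $m$ over the kernel of $\Gamma\to\Gamma_0$ and restrict it to $\Gamma_1$. This does not increase its norm. For large $R$, the resulting function equals $1$ on a word ball of radius $cR$ in $\Gamma_1$.

The lattice $\Gamma_1$ is cocompact, so the function $\chi$ of Section 2.3 has compact support. By the Švarc–Milnor lemma, the measure $\bar\omega_{c'R}$ is supported in that word ball if $c'>0$ is small enough. Inequality (2.4.2), with $p=\infty$ and $\sigma=2r-2$, now gives
$$
1\le C_\varepsilon R^{3-2r+\varepsilon}\|m\|_{MA}.
$$
For $R$ in a bounded range, use $\|m\|_{MA}\ge1$. ∎
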